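\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\ls}{\lesssim}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ac}{ac}

\begin{document}
\title[Touching g-SQG Patches for All $\alpha<1/2$]
{Well-Posedness and Finite Time Singularity\\ for Touching g-SQG Patches with Any $\alpha\in(0,\frac12)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

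\begin{abstract}
We show that smooth touching g-SQG patches on the plane can become singular in finite time for every $\alpha\in(0,\frac12)$, and that the patch problem is locally well-posed for all these $\alpha$ when the touches are sufficiently flat. With no assumption on the shape of the touches, we prove local well-posedness in suitable Sobolev spaces for $\alpha<\frac14$, and ill-posedness in every $H^\sigma$ with $\sigma\ge2$ for $\alpha\ge\frac14$. Our solutions are unique among all weak patch solutions. Well-posedness and blow-up for touching patches were previously known for $\alpha\le\frac16$.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{S1}

\textbf{Background and motivation.}
The generalized surface quasi-geostrophic equation (g-SQG) is
\begin{equation}\label{1.1}
\partial_t\theta+u\cdot\nabla\theta=0
\end{equation}
with the velocity
\begin{equation}\label{1.2}
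u\coloneqq-\nabla^\perp K*\theta,\qquad K(x)\coloneqq|x|^{-2\alpha},
\end{equation}
where $\alpha\in(0,\frac12)$ and $(x_1,x_2)^\perp\coloneqq(-x_2,x_1)$. Up to a constant factor, $u=-\nabla^\perp(-\Delta)^{-1+\alpha}\theta$, so this family connects the 2D Euler equation ($\alpha=0$) to SQG ($\alpha=\frac12$). In the \emph{patch problem}, $\theta$ is a finite linear combination of characteristic functions of moving domains. For patches with disjoint boundaries, its local theory goes back to Rodrigo \cite{Rod} and Gancedo \cite{Gan}; see \cite{KYZ,GanPat,Luo,CheSun} for later existence and uniqueness results.

The first singular solutions were found on the half-plane, for patches touching its boundary. Kiselev, Ryzhik, Yao, and Zlato\v s \cite{KRYZ,KYZ} obtained local well-posedness and finite time singularity there for $\alpha<\frac1{24}$, and Gancedo and Patel \cite{GanPat} did so for $\alpha<\frac16$ (see also \cite{MTXX}). Zlato\v s \cite{Zla} extended the singularity argument to $\alpha\le\frac14$ and noted that his bounds stop working near $\alpha=0.257$. For patches with $\alpha>\frac16$, his blow-up result is conditional on a local well-posedness theory. Jeon and Zlato\v s \cite{JeoZla} then removed the domain boundary. For $\alpha\le\frac16$ they proved well-posedness on $\bbR^2$ for $H^2$ patches that may touch, subject to a sign condition, and deduced finite time singularity for them. In a different regime, G\'omez-Serrano and Pasquariello \cite{GomPas} recently constructed unbounded fronts that form corners when $\alpha\in(\frac78,1)$.

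The purpose of this paper is to treat the remaining values $\alpha\in(\frac16,\frac12)$, which requires answering two questions. The first is how far the local theory extends. We show that for arbitrary touches the threshold in the Sobolev scale is exactly $\alpha=\frac14$, while for sufficiently flat touches there is no threshold below $\frac12$. The second is whether singularities still form when $\alpha$ is close to $\frac12$. We show that they do, by an argument that works for all $\alpha\in(0,\frac12)$ at once. This is the whole range of $\alpha>0$ in which patches generate bounded velocities.

\bigskip
\textbf{Patch boundaries and their touches.}
Fix a finite set $\mathcal L$ and strengths $\theta^\lambda\in\bbR\setminus\{0\}$ for $\lambda\in\mathcal L$. A \emph{configuration} is a family of bounded domains $\Omega^\lambda$, each enclosed by a $C^1$ simple closed curve $\Gamma^\lambda$. We orient $\Gamma^\lambda$ counterclockwise if $\theta^\lambda>0$ and clockwise if $\theta^\lambda<0$. Let $\Gamma$ be the abstract disjoint union of these oriented curves and $z\colon\Gamma\to\bbR^2$ the natural map. We also denote the configuration by $z$.

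For $p\in\Gamma$, the point at signed arclength $s$ from $p$ is $p+s$, and $|p-q|$ is the arclength distance of two points on the same curve. We let $\bT\coloneqq\partial_sz$, $\bN\coloneqq\bT^\perp$, and $\kappa\coloneqq\partial_s\bT\cdot\bN$. All norms of $z$ refer to arclength parametrizations. If $\mu$ is the measure on $\Gamma$ equal to $|\theta^\lambda|$ times arclength on $\Gamma^\lambda$, then Green's theorem turns \eqref{1.2} with $\theta=\sum_\lambda\theta^\lambda\chi_{\Omega^\lambda}$ into
\begin{equation}\label{1.3}
u(x)=\int_\Gamma K(x-z(q))\,\bT(q)\,d\mu(q).
\end{equation}

\begin{definition}\label{D1.1}
Indices $\lambda,\lambda'$ are \emph{compatible} if either $\theta^\lambda\theta^{\lambda'}>0$ and one of $\Omega^\lambda,\Omega^{\lambda'}$ contains the other, or $\theta^\lambda\theta^{\lambda'}<0$ and $\Omega^\lambda\cap\Omega^{\lambda'}=\emptyset$. A configuration is \emph{admissible} if $\Gamma^\lambda\cap\Gamma^{\lambda'}=\emptyset$ for all incompatible $\lambda,\lambda'$. It is \emph{flat of order $k$} if
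\[
A_k(z)\coloneqq\sup\frac{d(z(p),\Gamma^{\lambda})}{d(z(q),\Gamma^{\lambda})+|p-q|^k}<\infty,
\]
with the supremum over all $\lambda\in\mathcal L$ and all distinct $p,q\in\Gamma$ lying on a common curve.
\end{definition}

\emph{Remark.} Admissibility is the hypothesis on touches made in \cite{JeoZla}. Flatness of order $k$ holds if the $k$-th root of the distance to each curve is Lipschitz along the other curves. In particular, curves that share an arc and leave it with gap $e^{-1/|s|}$ are flat of all orders.
\smallskip

Let $\ac(z)$ be the arc-chord constant, the supremum of $|p-q|/|z(p)-z(q)|$ over distinct $p,q$ on a common curve. For an admissible $C^2$ configuration we let
\[
L(z)\coloneqq\max\Big\{\norm{z}_{L^\infty},\ \norm{\kappa}_{L^\infty},\ \max_\lambda\operatorname{length}(\Gamma^\lambda),\ \ac(z),\ \max_{\lambda,\lambda'\text{ incompatible}}d(\Gamma^\lambda,\Gamma^{\lambda'})^{-1}\Big\}.
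\]

\smallskip
\textbf{Patch solutions to \eqref{1.1}--\eqref{1.2} and the main results.}
We use the following two notions of solution.

\begin{definition}\label{D1.2}
A \emph{weak patch solution} on a time interval $I$ is a family of measurable sets $\Omega^{t,\lambda}$, bounded locally uniformly in $t\in I$, such that each $\chi^\lambda(t)\coloneqq\chi_{\Omega^{t,\lambda}}$ belongs to $C(I;L^1(\bbR^2))$ and solves $\partial_t\chi^\lambda+\nabla\cdot(u\chi^\lambda)=0$ in distributions. Here $u$ is given by \eqref{1.2} with $\theta=\sum_\lambda\theta^\lambda\chi^\lambda$. It is an \emph{$H^\sigma$ patch solution} if the sets form configurations $z^t$ whose curves are continuous in $t$ (uniformly, up to reparametrization) and $\norm{z^t}_{H^\sigma}$ is locally bounded on $I$.
\end{definition}

Throughout the paper, $m$ is the smallest integer greater than $\frac1{1-2\alpha}$, and
\begin{equation}\label{1.4}
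b\coloneqq1-\tfrac1m\in(2\alpha,1).
\end{equation}
Thus $m=2$ and $b=\frac12$ precisely when $\alpha<\frac14$. We start with the local theory.

\begin{theorem}\label{T1.3}
Let $z^0$ be an admissible $H^\sigma$ configuration, and assume one of the following.
\begin{enumerate}
\item[(i)] $\alpha\in(0,\frac14)$, $\sigma\in(\frac52,3]$, and $\sigma<\frac72-4\alpha$.
\item[(ii)] $\alpha\in(0,\frac12)$, $\sigma\ge m+1$ is an integer, and $z^0$ is flat of order $\sigma$.
\end{enumerate}
Then there are $T_{z^0}\in(0,\infty]$ and an $H^\sigma$ patch solution $z$ on $[0,T_{z^0})$ with initial data $z^0$. Every weak patch solution with these data agrees with $z$ while both exist. Each $z^t$ is admissible, and flat of order $\sigma$ in case (ii). The areas of the patches, the compatible pairs, and the pairs of touching boundaries do not depend on $t$. If $T_{z^0}<\infty$, then
\begin{align}
\sup_{t<T_{z^0}}\norm{\kappa^t}_{L^\infty}&=\infty\qquad\text{when }\alpha<\tfrac14,\label{1.5}\\
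\sup_{t<T_{z^0}}\big(\norm{z^t}_{C^m}+L(z^t)+A_m(z^t)\big)&=\infty\qquad\text{when }\alpha\ge\tfrac14.\label{1.6}
\end{align}
\end{theorem}

\emph{Remarks.}
1. The boundary points of our solutions move with the velocity $u$, so these are also patch solutions in the sense of \cite[Definition 1.5]{JeoZla}. The uniqueness claim assumes no boundary regularity of the competing solution, and it comes with a stability estimate (Proposition~\ref{P6.1}).
\smallskip

2. The criteria \eqref{1.5} and \eqref{1.6} do not involve $\sigma$. Hence $C^\infty$ data that are flat of all orders keep both properties on a common maximal interval $[0,T_{z^0})$.
\smallskip

Our second result is that these smooth solutions can break down for every $\alpha$.

\begin{theorem}\label{T1.4}
For each $\alpha\in(0,\frac12)$ there is an admissible $C^\infty$ configuration $z^0$ of four patches, flat of all orders, such that $T_{z^0}<\infty$ and
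\begin{equation}\label{1.7}
\sup_{t<T_{z^0}}\big(\norm{z^t}_{C^m}+\ac(z^t)\big)=\infty.
\end{equation}
When $\alpha<\frac14$, the curvature itself blows up as in \eqref{1.5}.
\end{theorem}

\emph{Remarks.}
1. So, as in \cite{KRYZ}, a boundary either loses regularity or forms a self-touch; the breakdown is not merely a loss of flatness. Moreover, Proposition~\ref{P7.1} shows that in every weak continuation with the symmetries of $z^0$, at some fixed time one patch lies in a quadrant and contains a triangle with a vertex at the origin.
\smallskip

2. By odd reflection, Theorems \ref{T1.3} and \ref{T1.4} also hold for the half-plane problem of \cite{KRYZ,GanPat}, with the hypotheses imposed on the reflected configuration.
\smallskip

The third result shows that the range of $\alpha$ in Theorem \ref{T1.3}(i) is optimal, and that flatness cannot be dropped from (ii) when $\alpha\ge\frac14$.

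\begin{theorem}\label{T1.5}
Let $\alpha\in(0,\frac12)$ and $\sigma\ge2$, and assume that $\alpha\ge\frac14$ or $\sigma<\frac12+\frac1{1-2\alpha}$. Then there is an admissible $H^\sigma$ configuration of two patches for which no $H^\sigma$ patch solution exists on any interval $[0,T]$ with $T>0$. If $\alpha>\frac14$ and $\sigma>2$, one can take two externally tangent unit discs with strengths $1$ and $-1$.
\end{theorem}

For $\sigma=2$ and $\alpha>\frac16$ this was predicted in the introduction of \cite{JeoZla}. The value $\frac14$ is also the threshold for the classes of continuous solutions on the half-plane studied in \cite{Zla,JKY}.

Three questions remain open here. We do not find all the $\sigma$ for which well-posedness holds when $\alpha<\frac14$; in particular, Theorem \ref{T1.3} does not contain the $H^2$ result of \cite{JeoZla} for $\alpha\le\frac16$. We do not determine which term in \eqref{1.7} diverges when $\alpha\ge\frac14$. And our singular solutions touch initially, so they do not settle the singularity problem for patches with disjoint boundaries.

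\bigskip
\textbf{Overview of the proofs.}
From \cite{JeoZla} we take the mollification of the kernel, the weights $|\theta^\lambda|$ with the symmetrization they permit, and the idea (see also \cite{JeoZla0}) that the normal component of $u$ is Lipschitz at the boundaries. These are set up in Sections \ref{S2} and \ref{S3}. In Section \ref{S4} we differentiate \eqref{1.3} by sliding both of its points along $\Gamma$ at unit speed, so that only differences between nearby arcs appear. In case (ii), arcs at distance $d$ remain $O(d)$ apart over a length $d^{1/\sigma}$, which allows us to interpolate these differences. In case (i) we show instead that nearby arcs rarely have very different curvatures. Section \ref{S5} removes the mollification. Section \ref{S6} proves uniqueness by weighting the symmetric difference of two solutions by the distance to the regular boundary, a device used for two-phase flows by Fischer and Hensel \cite{FisHen}.

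The singularity in Section \ref{S7} uses the doubly odd geometry and the moving trapezoid of \cite{KRYZ}. In \cite{KRYZ,GanPat,Zla}, the velocity on the trapezoid is estimated for the worst possible arrangement of the rest of the patch, which restricts $\alpha$. We prove instead that the complement of the patch has small density at every scale above that of the front. The velocity is then close to that of a completely filled quadrant, the g-SQG version of the Bahouri--Chemin flow \cite{BahChe}. The density is controlled through localized first moments, in which the leading self-interaction cancels by antisymmetry, as it does for the global moments used by Iftimie, Sideris, and Gamblin \cite{ISG}. Theorem~\ref{T1.5} is proved in Section \ref{S8}, and Appendix \ref{SA} contains the facts about curves that we need.

\bigskip
\textbf{Explanation of the role of flatness.}
Lemma \ref{L2.3} shows that the width $h$ of a thin gap between two boundaries approximately solves $\partial_th=ch^{1-2\alpha}\partial_xh$ in a moving frame. Formally, $h^{1-2\alpha}$ then solves the Burgers equation and breaks immediately unless it is Lipschitz. For a generic smooth touch we have $h\sim x^2$, which explains the threshold $\alpha=\frac14$. For a touch that is flat of order greater than $\frac1{1-2\alpha}$, this obstruction is absent.

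\smallskip
Below, $A\ls B$ means $A\le CB$, where $C$ depends only on $\alpha$, $\sigma$, the strengths, and the constants in the hypotheses at hand. It never depends on the mollification parameter.

\section{Estimates on the velocity and their consequences}\label{S2}

For $\eps\in[0,1]$ let $K_\eps(x)\coloneqq(\eps^2+|x|^2)^{-\alpha}$, so that $|\nabla^jK_\eps(x)|\le C_j|x|^{-j-2\alpha}$. Let $u_\eps$ be given by \eqref{1.2}, or equivalently \eqref{1.3}, with $K_\eps$ in place of $K$. Rearrangement gives
\begin{equation}\label{2.1}
\int_S|x-y|^{-1-2\alpha}\,dy\ls|S|^{\frac12-\alpha}
\end{equation}
for measurable $S\subseteq\bbR^2$, so $\norm{u_\eps}_{L^\infty}$ is bounded in terms of the areas of the patches.

For $(p,q)\in\Gamma^2$ let $w\coloneqq z(p)-z(q)$, and let $\varphi$ be the angle from $\bT(p)$ to $\bT(q)$. For a function $F$ on $\Gamma^2$ we write $\partial F(p,q)\coloneqq\frac d{ds}F(p+s,q+s)|_{s=0}$. Then
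\[
\partial w=\bT(p)-\bT(q),\qquad\partial\varphi=\kappa(q)-\kappa(p),\qquad\sin\varphi=\bT(q)\cdot\bN(p),\qquad|\sin\varphi|\le|\partial w|.
\]
Since $\mu$ is shift invariant, we also have $\partial_s\int F(p,q)\,d\mu(q)=\int\partial F(p,q)\,d\mu(q)$.

If the lengths and curvatures are bounded, Lemma \ref{LA.1}(a) and \eqref{1.4} yield
\begin{equation}\label{2.2}
\sup_{p\in\Gamma}\int_\Gamma\big(|w|^{b-1-2\alpha}+|w|^{-2\alpha}\big)\,d\mu(q)\ls1.
\end{equation}
By Schur's test, this kernel defines a bounded operator on $L^2(\mu)$.

Let $\Lambda_\eps(z)$ be the smallest number such that for all $p\in\Gamma$ and $x\in\bbR^2$,
\begin{equation}\label{2.3}
\norm{\partial_s(u_\eps\circ z)}_{L^\infty}\le\Lambda_\eps(z)\quad\text{and}\quad\big|[u_\eps(x)-u_\eps(z(p))]\cdot\bN(p)\big|\le\Lambda_\eps(z)\,|x-z(p)|.
\end{equation}
The next lemma is a version of \cite[Lemmas 2.6 and 2.8]{JeoZla}.

\begin{lemma}\label{L2.1}
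If the lengths and curvatures of an admissible $C^2$ configuration are bounded by $M$ and $|\sin\varphi|\le M|w|^b$ on $\Gamma^2$, then $\Lambda_\eps(z)\ls1$ for all $\eps\in[0,1]$.
\end{lemma}

\begin{proof}
It suffices to take $\eps>0$. The curves are closed, so $\int\nabla K_\eps(w)\cdot\bT(q)\,d\mu(q)=0$ and
\[
\partial_s(u_\eps\circ z)(p)=\int_\Gamma\big[(\nabla K_\eps(w)\cdot\bT(p))\,\bT(q)-(\nabla K_\eps(w)\cdot\bT(q))\,\bT(p)\big]\,d\mu(q).
\]
The integrand has length $|\nabla K_\eps(w)||\sin\varphi|$, so \eqref{2.2} gives the first bound. Next,
\[
[u_\eps(x)-u_\eps(z(p))]\cdot\bN(p)=\int_\Gamma[K_\eps(x-z(q))-K_\eps(w)]\sin\varphi\,d\mu(q).
\]
Let $r\coloneqq|x-z(p)|$. Where $|w|\ge2r$, the integrand is $O(r|w|^{b-1-2\alpha})$. By Lemma \ref{LA.1}(a), the rest of $\Gamma$ contributes $O(\min\{r,1\}^br^{1-2\alpha})=O(r)$.
\end{proof}

By a \emph{Lagrangian solution} for $K_\eps$ on $[0,T]$ we mean a family $z^t$ of admissible $C^2$ configurations with $t$-independent areas and compatible pairs, together with a Lipschitz map $Z\colon[0,T]\times\Gamma\to\bbR^2$ with the following properties: $Z(0,\cdot)=z^0$, the map $Z(t,\cdot)$ is a bi-Lipschitz parametrization of each curve of $z^t$, and $\partial_tZ=u_\eps(t,Z)$. We call the paths $Z(\cdot,p)$ \emph{particles}.

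\begin{lemma}\label{L2.2}
If a Lagrangian solution satisfies $\int_0^T\Lambda_\eps(z^t)\,dt\le B$, then the following hold on $[0,T]$.
\begin{enumerate}
\item[(a)] The length of an arc between two particles, and the distance from a particle to any of the curves, change by factors in $[e^{-B},e^B]$. In particular, $A_k(z^t)\le e^{(k+1)B}A_k(z^0)$.
\item[(b)] If $L(z^0)\le M$ and $\sup_t\norm{\kappa^t}_{L^\infty}\le M$, then $L(z^t)\le C(M,B,T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Lambda\coloneqq\Lambda_\eps(z^t)$. The claim about arcs follows from $|\partial_t\partial_sZ|\le\Lambda|\partial_sZ|$. The function $\rho(t)\coloneqq d(Z(t,p),\Gamma^{t,\lambda})$ is Lipschitz. If it is positive and differentiable at $t$ and the distance is attained at $Z(t,q)$, then $\rho'(t)=\partial_t|Z(t,p)-Z(t,q)|$. The chord is normal to $\Gamma^{t,\lambda}$, so \eqref{2.3} gives $|\rho'|\le\Lambda\rho$. This proves (a).

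In (b) only the arc-chord constant needs attention. Let $r\coloneqq e^{-B}/M$. Particles with initial arclength distance at most $r$ stay within arclength $1/M$, so their chord is at least half of their arc. Let $\rho(t)$ now be the shortest chord between particles on one curve whose initial arclength distance is at least $r$. If $\rho(t)<e^{-B}r/2$, then every minimizing pair has initial distance greater than $r$, so its chord is normal to the curve. Hence $\rho'\ge-\Lambda\rho$ at almost all such times, and $\rho(t)\ge e^{-B}\min\{\rho(0),e^{-B}r/2\}$.
\end{proof}

The last lemma of this section describes the gap between two arcs. It is only used in Sections \ref{S7} and \ref{S8}.

\begin{lemma}\label{L2.3}
Let $\gamma\in(0,1)\setminus\{2\alpha\}$ and $\nu\coloneqq\min\{1,1+\gamma-2\alpha\}$. Consider a weak patch solution on an interval $I$ with $C^1$ boundaries of total length at most $M$. Assume that in $(-2a,2a)^2$ these consist of the graphs of $f(t,\cdot)$ and $g(t,\cdot)$, which belong to different patches and are both oriented from left to right. Assume also that $|f|,|g|\le a$, that their $C^{1,\gamma}$ norms in $x$ are at most $M$, and that $f,g,\partial_xf,\partial_xg$ are continuous in $(t,x)$. Then $h\coloneqq f-g$ is $C^1$, and on $I\times[-a,a]$ we have
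\begin{equation}\label{2.4}
\big|\partial_th+(v-\eta|h|^{1-2\alpha})\,\partial_xh\big|\ls|h|^\nu,
\end{equation}
where $v,\eta$ are continuous, $|v|\ls1$, $|v(t,x)-v(t,x')|\ls|x-x'|^\nu$, and $1\ls\eta\ls1$.
\end{lemma}

We call the solutions of $Y'=(v-\eta|h|^{1-2\alpha})(t,Y)$ \emph{characteristics}. They exist by Peano's theorem, and along each of them $|\frac d{dt}h|\ls|h|^\nu$. We will not need them to be unique.

\begin{proof}
Primes denote $\partial_x$. Definition \ref{D1.2} gives $\partial_tf=u(x,f)\cdot(-f',1)$ and the same for $g$, so both functions are $C^1$. Let $\theta_f,\theta_g$ be the absolute values of the two strengths, and let $\zeta\in C_c^\infty(-2a,2a)$ equal $1$ on $[-\frac32a,\frac32a]$. On $[-a,a]^2$ we have
\[
u(x,y)=\sum_{l\in\{f,g\}}\theta_l\int_\bbR K(\xi,y-l(x-\xi))\,(1,l'(x-\xi))\,\zeta(x-\xi)\,d\xi+\tilde u(x,y)
\]
with $\tilde u$ bounded and Lipschitz. Let $B_l(x,y)$ be the first component of the integral. We will use that for $0<r\ls1$,
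\begin{equation}\label{2.5}
\int_{|\xi|\le4a}\min\{|\xi|^{\gamma-2\alpha},\,r|\xi|^{\gamma-1-2\alpha}\}\,d\xi\ls r^\nu.
\end{equation}

We have $\partial_th=-u_1(x,g)h'+[u(x,f)-u(x,g)]\cdot(-f',1)$. By \eqref{2.5}, replacing $l'(x-\xi)$ by $l'(x)$ in the last bracket causes an error $O(|h|^\nu)$. After that the term $l=f$ vanishes, and the term $l=g$ equals $-\theta_g[B_g(x,f)-B_g(x,g)]h'$. Hence
\begin{equation}\label{2.6}
\partial_th+\big[\theta_fB_f(x,g)+\theta_gB_g(x,f)+\tilde u_1(x,g)\big]h'=O(|h|^\nu).
\end{equation}
With $P(x,\xi)\coloneqq f(x)-f(x-\xi)$,
\[
B_f(x,f)-B_f(x,g)=\int_\bbR[K(\xi,P)-K(\xi,P-h(x))]\,\zeta(x-\xi)\,d\xi.
\]
Replacing $P$ by $f'(x)\xi$ and then $\zeta$ by $1$ again costs $O(|h|^\nu)$. Completing the square shows that the resulting integral is
\[
c_\alpha(1+f'^2)^{\alpha-1}|h|^{1-2\alpha},\qquad c_\alpha\coloneqq\int_\bbR\big[|s|^{-2\alpha}-(1+s^2)^{-\alpha}\big]\,ds>0.
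\]
The same holds with $f$ and $g$ interchanged. So \eqref{2.6} gives \eqref{2.4} with
\[
v\coloneqq\theta_fB_f(x,f)+\theta_gB_g(x,g)+\tilde u_1(x,g),\qquad\eta\coloneqq c_\alpha\sum_{l\in\{f,g\}}\theta_l(1+l'^2)^{\alpha-1}.
\]
Finally, $|P(x,\xi)-P(x',\xi)|\ls\min\{|\xi|r^\gamma,r|\xi|^\gamma\}$ for $r\coloneqq|x-x'|$. Integrating this against $|\xi|^{-1-2\alpha}$ gives the modulus of continuity of $v$.
\end{proof}

\section{The mollified equations}\label{S3}

Let $\eps>0$. Then $\nabla^\perp K_\eps$ is smooth with bounded derivatives, so Picard iteration solves \eqref{1.1} with velocity $u_\eps$ globally, and the flow consists of smooth area-preserving diffeomorphisms. The images $z^t_\eps$ of an admissible $H^\sigma$ configuration $z^0$ with $\sigma>\frac52$ thus form a Lagrangian solution that is continuous in $H^\sigma$. We often drop $t$ and $\eps$ from the notation.

Let $D_t$ be the time derivative along particles, and define
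\[
U\coloneqq(u_\eps\circ z)\cdot\bN=\int_\Gamma K_\eps(w)\sin\varphi\,d\mu(q),\qquad\mathcal Tf(p)\coloneqq\int_\Gamma K_\eps(w)\cos\varphi\,\partial_sf(q)\,d\mu(q).
\]
Integration by parts shows that for fixed $\eps$, the operator $\mathcal T$ is bounded on $L^2$ as well as on $H^1$. For $j\ge1$ let
\begin{equation}\label{3.1}
R_j(p)\coloneqq\int_\Gamma\Theta_j\,d\mu(q),\qquad\Theta_j\coloneqq\partial^j[K_\eps(w)\sin\varphi]-K_\eps(w)\cos\varphi\,\partial^j\varphi.
\end{equation}
Note that $\Theta_j$ contains at most $j$ derivatives of $z$.

\begin{lemma}\label{L3.1}
For any integer $n\in[0,\sigma-2]$ we have
\begin{equation}\label{3.2}
D_t\partial_s^n\kappa=\mathcal T\partial_s^n\kappa+G_n,\qquad G_n\coloneqq R_{n+2}+\sum_{i=0}^n\partial_s^i\big(\kappa U\partial_s^{n-i}\kappa\big).
\end{equation}
\end{lemma}

\begin{proof}
At a fixed time, both sides are $L^2$-valued continuous functions of the parametrized curves in $H^\sigma$. So we may assume that the curves are smooth. Let
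\[
V\coloneqq(u_\eps\circ z)\cdot\bT=\int_\Gamma K_\eps(w)\cos\varphi\,d\mu(q).
\]
Then $D^\perp\coloneqq D_t-V\partial_s$ is the time derivative for the motion with velocity $U\bN$, so $D^\perp\kappa=\partial_s^2U+\kappa^2U$ and $[D^\perp,\partial_s]=\kappa U\partial_s$. With $f\coloneqq\partial_s^n\kappa$, induction shows that $D^\perp f$ equals $\partial_s^{n+2}U$ plus the sum in \eqref{3.2}. Since $\partial^{n+2}\varphi=\partial_sf(q)-\partial_sf(p)$, we have $\partial_s^{n+2}U=R_{n+2}+\mathcal Tf-V\partial_sf$, and \eqref{3.2} follows.
\end{proof}

We use the norms $\norm f_{H^\beta}\coloneqq\norm{(1-\partial_s^2)^{\beta/2}f}_{L^2(\mu)}$, taken on the curves at the time in question.

\begin{lemma}\label{L3.2}
Assume that $L(z_\eps^t)\le M$ and $|\partial w|\le M|w|^b$ for $t\in[0,T]$. If $D_tf=\mathcal Tf+g$, then for all $\beta\in[0,1]$ and $t\in[0,T]$,
\[
\norm{f(t)}_{H^\beta}\le e^{Ct}\norm{f(0)}_{H^\beta}+\int_0^te^{C(t-\tau)}\norm{g(\tau)}_{H^\beta}\,d\tau
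\]
with $C\ls1$.
\end{lemma}

\begin{proof}
The kernel $a\coloneqq K_\eps(w)\cos\varphi$ is symmetric, and $|\partial a|\ls|w|^{b-1-2\alpha}+|w|^{-2\alpha}$. By \eqref{2.2},
\[
\int_\Gamma f\,\mathcal Tf\,d\mu=\frac12\iint a\,\partial[f(p)f(q)]\,d\mu\,d\mu=-\frac12\iint\partial a\,f(p)f(q)\,d\mu\,d\mu\ls\norm f_{L^2}^2.
\]
The measure $\mu$ is stretched at the rate $S\coloneqq\bT\cdot\partial_s(u_\eps\circ z)$, which is bounded by Lemma~\ref{L2.1}. So the solution operator of $D_tf=\mathcal Tf$ from time $\tau$ to time $t$ has $L^2$ norm at most $e^{C(t-\tau)}$. A solution of this equation also satisfies
\[
D_t\partial_sf=\mathcal T\partial_sf+\int_\Gamma\partial a\,\partial_sf(q)\,d\mu(q)-S\,\partial_sf,
\]
so the same bound holds in $H^1$. Complex interpolation gives it in $H^\beta$, and Duhamel's formula finishes the proof.
\end{proof}

\section{Uniform-in-$\eps$ estimates}\label{S4}

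We will control
\[
X(z)\coloneqq\begin{cases}1+\norm\kappa_{H^{\sigma-2}}&\text{in case (i) of Theorem \ref{T1.3}},\\1+\norm{\partial_s^{\sigma-2}\kappa}_{L^2}&\text{in case (ii)}.\end{cases}
\]
Each curve has total curvature $\pm2\pi$. So when $\norm z_{L^\infty}$ is bounded and the lengths are bounded above and below, a bound on $X(z)$ yields bounds on $\norm z_{H^\sigma}$ and $\norm z_{C^m}$. By Lemma \ref{L3.2}, our task is to estimate $G_n$ linearly in $X$. We start with case (ii).

\begin{lemma}\label{L4.1}
In case (ii), if $L(z)+A_\sigma(z)+\norm z_{C^m}\le M$, then $\norm{G_{\sigma-2}}_{L^2}\ls X(z)$.
\end{lemma}

\begin{proof}
Write $k\coloneqq\sigma\ge3$ and $g\coloneqq|\partial_s^kz|+|\partial_s^{k-2}\kappa|$. Since $\kappa$ is bounded, the Gagliardo--Nirenberg product estimates give $\norm g_{L^2}\ls X$. Let
\[
F(p,q)\coloneqq1+\mathcal Mg(p)+\mathcal Mg(q),
\]
with $\mathcal M$ the Hardy--Littlewood maximal operator along the curves. We claim that for $1\le j\le k$ and almost all $(p,q)$,
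\begin{equation}\label{4.1}
|\Theta_j|\ls\big(|w|^{b-1-2\alpha}+|w|^{-2\alpha}\big)F.
\end{equation}

Fix $(p,q)$ with $d\coloneqq|w|>0$, and define $\ell>0$ and $E$ by
\[
E\coloneqq F\ell^k=\min\{d,\,d^b\ell\}.
\]
Then $\ell\le d^{1/k}\ls1$. Consider $w$ and $\varphi$ at $(p+s,q+s)$ as functions of $s\in[-\ell,\ell]$. By Lemma \ref{LA.3} we have $|w|\ls d$ and $|\partial w|\ls d^b$ there, so $|w(s)-w(0)|\ls E$. The continuous branch of $\varphi$ with $|\varphi(0)|\le\pi$ satisfies $|\varphi|\ls d^b$. Since $F\ell^{k-1}\le d^b$, the interpolation inequality \eqref{A.2} gives at $s=0$
\begin{equation}\label{4.2}
|\partial^iw|\ls E\ell^{-i}\quad(1\le i\le k),\qquad|\partial^i\varphi|\ls d^b\ell^{-i}\quad(0\le i\le k-1).
\end{equation}
Applying \eqref{A.2} to the bounded function $\partial\varphi$ on the scale $F^{-1/(k-2)}$ also gives
\begin{equation}\label{4.3}
|\partial^i\varphi|\ls F^{(i-1)/(k-2)}\qquad(1\le i\le k-1).
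\end{equation}

Now expand $\Theta_j$. A term containing $\nabla^nK_\eps$ with $n\ge1$ has $n$ factors $\partial^iw$. It also has either the factor $\sin\varphi$ or at least one factor $\partial^i\varphi$, and the orders add up to $j$. By \eqref{4.2}, it is
\[
\ls d^{-2\alpha}(E/d)^n\,d^b\,\ell^{-j}\ls d^{b-1-2\alpha}E\ell^{-k}=d^{b-1-2\alpha}F.
\]
Every other term is bounded by a multiple of $d^{-2\alpha}\prod_{l=1}^r|\partial^{i_l}\varphi|$, with $r\ge2$ and $\sum_li_l=j$. This is $\ls d^{-2\alpha}F$ by \eqref{4.3}, which proves \eqref{4.1}.

From \eqref{4.1} and \eqref{2.2} we get $\norm{R_j}_{L^2}\ls X$ for $j\le k$. Then \eqref{3.1} and \eqref{4.3} yield $\norm U_{H^{k-2}}\ls X$. Since $\kappa$ and $U$ are bounded, the product estimates now also bound the sum in \eqref{3.2} by $CX$ in $L^2$.
\end{proof}

Without flatness the scale $\ell$ above is not available. Its role is taken by Lemma \ref{LA.4}.

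\begin{lemma}\label{L4.2}
In case (i), if $L(z)\le M$, then $\norm{G_0}_{H^{\sigma-2}}\ls X(z)$.
\end{lemma}

\begin{proof}
Let $\beta\coloneqq\sigma-2\in(\frac12,1]$. Lemmas \ref{LA.1} and \ref{L2.1} show that $U$ is Lipschitz, so $\norm{\kappa^2U}_{H^\beta}\ls X$. It remains to estimate $R_2$.

Write $K_\eps=\sum_yK^y$ over dyadic $y>0$, where $K^y$ is supported in $\{\frac y4\le|x|\le y\}$ and $|\nabla^jK^y|\ls y^{-j-2\alpha}$ for $j\le3$. Only $y\ls1$ contribute. Let $R^y$ and $\Theta^y$ be $R_2$ and $\Theta_2$ with the kernel $K^y$. Then $\Theta^y=a_0+a_1\cdot J$, where
\begin{gather*}
a_0\coloneqq\nabla^2K^y(w)(\partial w,\partial w)\sin\varphi,\qquad J\coloneqq\big(\partial^2w,\ \partial\varphi,\ (\partial\varphi)^2\big),\\
a_1\coloneqq\big(\nabla K^y(w)\sin\varphi,\ \ 2\nabla K^y(w)\cdot\partial w\,\cos\varphi,\ \ -K^y(w)\sin\varphi\big).
\end{gather*}
By Lemma \ref{LA.1}(b), $|\partial w|\ls|w|^{1/2}$. Hence there is $C_1\ls1$ such that if $|w(p+s,q+s)|\le y$ for some $|s|\le\sqrt y$, then $|w(p+s,q+s)|\le C_1y$ for all $|s|\le\sqrt y$. Let $\omega\coloneqq\omega_{C_1y}$ be the function from Lemma \ref{LA.4}. Whenever $|w|\le C_1y$, we have $|\partial w|^2\ls y\,\omega(p)$ and $|J|\ls\omega(p)$. Therefore, with $\omega=\omega(p)$,
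\begin{gather*}
|\Theta^y|\ls y^{-\frac12-2\alpha}\omega^{3/2},\qquad|a_1|\ls y^{-\frac12-2\alpha},\\
|\partial a_0|\ls y^{-1-2\alpha}\omega^2,\qquad|\partial a_1|\ls y^{-1-2\alpha}\omega.
\end{gather*}
Lemma \ref{LA.4} gives $\norm{\omega^2}_{L^2}\ls\norm{\omega^{3/2}}_{L^2}\ls y^{1/4}X$. For each $p$, the set of $q$ with $|w|\le C_1y$ has measure $\ls y$. So
\begin{equation}\label{4.4}
\norm{R^y}_{L^2}\ls y^{\frac34-2\alpha}X.
\end{equation}

Let $\delta_\tau$ denote the increment under the shift of all arguments by $\tau\in(0,\sqrt y]$. Then $\delta_\tau\Theta^y$ vanishes unless $|w|\le C_1y$, and in that case
\[
|\delta_\tau\Theta^y|\ls y^{-1-2\alpha}\int_0^\tau\big[\omega(p+s)^2+\omega(p)^2\big]\,ds+y^{-\frac12-2\alpha}\big(|\delta_\tau\kappa(p)|+|\delta_\tau\kappa(q)|+\tau\big).
\]
Integrating in $q$ and using Schur's test, we obtain
\begin{equation}\label{4.5}
\norm{\delta_\tau R^y}_{L^2}\ls\tau\,y^{\frac14-2\alpha}X+y^{\frac12-2\alpha}\norm{\delta_\tau\kappa}_{L^2}.
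\end{equation}
If $\beta<1$, we estimate $\int_0^\infty\tau^{-1-2\beta}\norm{\delta_\tau R^y}_{L^2}^2\,d\tau$ by \eqref{4.5} for $\tau\le\sqrt y$ and by \eqref{4.4} for $\tau>\sqrt y$. If $\beta=1$, we divide \eqref{4.5} by $\tau$ and let $\tau\to0$. In both cases,
\[
\norm{R^y}_{H^\beta}\ls y^{\frac34-2\alpha-\frac\beta2}X.
\]
The exponent is positive because $\sigma<\frac72-4\alpha$, so we can sum over $y$.
\end{proof}

Let us denote
\[
H(z)\coloneqq\begin{cases}L(z)+\norm z_{C^m}&\text{in case (i)},\\L(z)+\norm z_{C^m}+A_\sigma(z)&\text{in case (ii)}.\end{cases}
\]

\begin{proposition}\label{P4.3}
If $H(z)\le M$, then $|\partial w|\ls|w|^b$ and $\Lambda_\eps(z)\ls1$ for all $\eps\in[0,1]$. If $\eps>0$ and $H(z_\eps^t)\le M$ on $[0,T]$, then $X(z_\eps^t)\le e^{Ct}X(z^0)$ there, with $C\ls1$.
\end{proposition}

\begin{proof}
The first claim follows from Lemmas \ref{LA.1}(b), \ref{LA.3}, and \ref{L2.1}. For the second, apply Lemma \ref{L3.2} to \eqref{3.2}, with $(n,\beta)=(0,\sigma-2)$ in case (i) and $(n,\beta)=(\sigma-2,0)$ in case~(ii). Then use Lemma \ref{L4.2} or \ref{L4.1} and Gr\"onwall's inequality.
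\end{proof}

\section{Existence of solutions}\label{S5}

\begin{proposition}\label{P5.1}
Let $z^0$ be as in Theorem \ref{T1.3}. There is $T_0\in(0,1]$, depending only on an upper bound on $H(z^0)+X(z^0)$, and an $H^\sigma$ patch solution on $[0,T_0]$ with initial data $z^0$. It is a Lagrangian solution for $K$, and $M\coloneqq\sup_{t\le T_0}H(z^t)<\infty$. Moreover,
\begin{equation}\label{5.1}
X(z^t)\le e^{C(M)t}X(z^0)\qquad\text{for }t\in[0,T_0].
\end{equation}
\end{proposition}

\begin{proof}
Let $T_\eps\in(0,1]$ be the largest time such that $\int_0^{T_\eps}\Lambda_\eps(z^t_\eps)\,dt\le1$ and $X(z_\eps^t)\le2X(z^0)$ on $[0,T_\eps]$. On this interval the velocity is bounded by \eqref{2.1}, and the lengths are comparable to the initial ones by Lemma \ref{L2.2}(a). Hence $\norm{z_\eps^t}_{C^m}$ is bounded, and then so is $H(z_\eps^t)$ by Lemma \ref{L2.2}. These bounds depend only on $H(z^0)+X(z^0)$. Proposition \ref{P4.3} now gives $T_\eps\ge T_0$ with $T_0$ as claimed.

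On $[0,T_0]$ the particle maps $Z_\eps$ are uniformly Lipschitz, and uniformly bi-Lipschitz on each curve. So along some sequence $\eps\to0$ they converge uniformly to a map $Z$ that parametrizes simple closed curves $z^t$. The constant-speed parametrizations of $z_\eps^t$ are bounded in $H^\sigma$, which embeds compactly in $C^m$. Therefore the curves converge in $C^m$ uniformly in $t$, and $X(z^t)\le\liminf X(z_\eps^t)$.

The characteristic functions of the patches converge in $L^1$, so areas, inclusions, and disjointness persist. Incompatible boundaries stay a fixed distance apart and so remain incompatible. Since $\nabla K_\eps\to\nabla K$ in $L^1_{\rm loc}$, \eqref{2.1} shows that $u_\eps\to u$ locally uniformly. We can thus pass to the limit in the transport equations and in $\partial_tZ_\eps=u_\eps(t,Z_\eps)$. The bound on $H$ also passes to the limit.

Finally, $\norm{z_\eps^t}_{C^m}\le M+1$ on $[0,T_0]$ for all small $\eps$ in the sequence. Lemma \ref{L2.2} with $B=1$ then bounds $H(z_\eps^t)$ in terms of $M$ alone, and Proposition \ref{P4.3} yields \eqref{5.1}.
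\end{proof}

\begin{proof}[Proof of existence in Theorem \ref{T1.3}]
Iterating Proposition \ref{P5.1} gives a solution on an interval $[0,T_{z^0})$ on which $H+X$ is locally bounded, with
\begin{equation}\label{5.2}
\sup_{t<T_{z^0}}\big(H(z^t)+X(z^t)\big)=\infty\qquad\text{if }T_{z^0}<\infty.
\end{equation}
Areas and compatible pairs are preserved by construction, and touching pairs by Lemma~\ref{L2.2}(a). We prove \eqref{1.5} and \eqref{1.6} in Section \ref{S7}.
\end{proof}

\section{Uniqueness of solutions}\label{S6}

We need one inequality for a maximal function with one-dimensional scaling.

\begin{lemma}\label{L6.0}
Let the lengths and curvatures of $z$ be bounded by $M$, and let $S\subseteq\bbR^2$ be bounded and measurable. Then $\mathfrak m(x)\coloneqq\sup_{r>0}r^{-1}|S\cap B_r(x)|$ satisfies
\[
\int_S\mathfrak m\,dx\ls\int_Sd(x,z(\Gamma))\,dx.
\]
\end{lemma}

\begin{proof}
Let $N_\delta$ be the closed $\delta$-neighborhood of $z(\Gamma)$. Since $z(\Gamma)$ is a union of boundedly many Lipschitz graphs (see the proof of Lemma \ref{LA.1}), we have $|N_\delta\cap B_r(x)|\le C_1\delta r$ for all $x,r,\delta$, with $C_1\ls1$. Given $\tau>0$, let $\delta\coloneqq\tau/(2C_1)$. Every point of $\{\mathfrak m>\tau\}$ is the center of a ball $B_r$ with $|S\cap B_r|>\tau r$, and then $|(S\setminus N_\delta)\cap B_r|\ge\tau r/2$. By Vitali's lemma, there are disjoint such balls, with radii $r_i$, whose fivefold dilates cover $\{\mathfrak m>\tau\}$. Hence
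\[
|\{\mathfrak m>\tau\}\cap N_\delta|\le\sum_i5C_1\delta r_i\le5|S\setminus N_\delta|.
\]
So $|\{\mathfrak m>\tau\}\cap S|\le6|S\setminus N_{\tau/(2C_1)}|$, and we integrate in $\tau$.
\end{proof}

\begin{proposition}\label{P6.1}
Let $z$ be the solution from Section \ref{S5}, and let $\tilde\Omega^{t,\lambda}$ be any weak patch solution with the same strengths on $[0,T]$, where $T<T_{z^0}$. Then
\[
E(t)\coloneqq\sum_{\lambda\in\mathcal L}|\theta^\lambda|\int_{\Omega^{t,\lambda}\triangle\tilde\Omega^{t,\lambda}}d(x,\Gamma^{t,\lambda})\,dx
\]
satisfies $E(t)\le e^{Ct}E(0)$ on $[0,T]$. Here $C$ depends only on $\sup_{t\le T}H(z^t)$ and the radius of a ball containing all the sets.
\end{proposition}

\begin{proof}
Let $\zeta^\lambda(t,x)$ be $\sgn(\theta^\lambda)\,d(x,\Gamma^{t,\lambda})$ inside $\Omega^{t,\lambda}$ and the negative of this outside. It is Lipschitz in $(t,x)$. If it is differentiable at $(t,x)$ and $z^t(p)\ne x$ is a nearest point to $x$ on $\Gamma^{t,\lambda}$, then comparison with the distance to that particle gives
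\[
\nabla\zeta^\lambda=\bN(p),\qquad\partial_t\zeta^\lambda=-u(z^t(p))\cdot\bN(p).
\]
So \eqref{2.3} and Proposition \ref{P4.3} show that almost everywhere,
\begin{equation}\label{6.1}
|\partial_t\zeta^\lambda+u\cdot\nabla\zeta^\lambda|\ls|\zeta^\lambda|,\qquad|\nabla\zeta^\lambda(x)-\nabla\zeta^{\lambda'}(y)|\ls\big(|x-y|+|\zeta^\lambda(x)|+|\zeta^{\lambda'}(y)|\big)^b.
\end{equation}

Let $\tilde\chi^\lambda$ and $\tilde u$ belong to the second solution. Set $\rho^\lambda\coloneqq\theta^\lambda(\chi^\lambda-\tilde\chi^\lambda)$, $S^\lambda\coloneqq\{\rho^\lambda\ne0\}$, and $S\coloneqq\bigcup_\lambda S^\lambda$. Then $E=\sum_\lambda\int\rho^\lambda\zeta^\lambda\,dx$. By mollification, $\zeta^\lambda$ may be used as a test function for both solutions. Also $\chi^\lambda\nabla\zeta^\lambda=\nabla(\chi^\lambda\zeta^\lambda)$, so $\int\chi^\lambda(u-\tilde u)\cdot\nabla\zeta^\lambda\,dx=0$. Therefore
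\[
E'=\sum_\lambda\int\rho^\lambda(\partial_t\zeta^\lambda+u\cdot\nabla\zeta^\lambda)\,dx-\sum_\lambda\int\rho^\lambda(u-\tilde u)\cdot\nabla\zeta^\lambda\,dx.
\]
The first sum is $O(E)$ by \eqref{6.1}. Since $u-\tilde u=-\nabla^\perp K*\sum_{\lambda'}\rho^{\lambda'}$ and $\nabla^\perp K$ is odd, the remaining term equals
\[
\frac12\sum_{\lambda,\lambda'}\iint\rho^\lambda(x)\rho^{\lambda'}(y)\,\nabla^\perp K(x-y)\cdot\big[\nabla\zeta^\lambda(x)-\nabla\zeta^{\lambda'}(y)\big]\,dy\,dx.
\]
By \eqref{6.1}, symmetry, and $b>2\alpha$, this is
\[
\ls\sum_\lambda\int_{S^\lambda}\int_S\Big(|x-y|^{b-1-2\alpha}+|\zeta^\lambda(x)|^{2\alpha}|x-y|^{-1-2\alpha}\Big)\,dy\,dx.
\]
We have $|S\cap B_r(x)|\le\min\{\pi r^2,\mathfrak m(x)r\}$. Summing over dyadic $r$ bounds the inner integral by a multiple of $\mathfrak m+|\zeta^\lambda|^{2\alpha}\mathfrak m^{1-2\alpha}\ls\mathfrak m+|\zeta^\lambda|$. Lemma \ref{L6.0} now gives $E'\ls E$.
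\end{proof}

The uniqueness claim in Theorem \ref{T1.3} is the case $E(0)=0$.

\section{The blow-up criteria and the proof of Theorem \ref{T1.4}}\label{S7}

\begin{proof}[Proof of \eqref{1.5} and \eqref{1.6}]
Let $T_{z^0}<\infty$. If $H(z^t)$ were bounded on $[0,T_{z^0})$, then applying \eqref{5.1} on successive intervals would bound $X(z^t)$, contrary to \eqref{5.2}. So it suffices to show that $H$ is bounded when the relevant supremum is finite.

If $\alpha\ge\frac14$, then Lemma \ref{LA.3} with $k=m$ and Lemma \ref{L2.1} bound $\Lambda_0(z^t)$. Lemma \ref{L2.2}(a) then bounds $A_\sigma$, and hence $H$.

If $\alpha<\frac14$, the length of each curve has time derivative $-\int\kappa\,u\cdot\bN\,ds$, so it grows at most exponentially. Lemmas \ref{LA.1}(a) and \ref{L2.1} again bound $\Lambda_0(z^t)$, because $b=\frac12$. Since $m=2$, Lemma \ref{L2.2} bounds $H$.
\end{proof}

We now turn to singularity formation. Let $Q\coloneqq(0,\infty)^2$ and $Q_r\coloneqq(0,r)^2$. We call a weak patch solution \emph{doubly odd} if it consists of a set $\Omega^t\subseteq Q$ with strength $-1$ and its three reflections, with strengths that make $\theta$ odd in both variables. In the rest of this section $\eps$ is a parameter of the initial data.

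\begin{proposition}\label{P7.1}
For each $\alpha\in(0,\frac12)$ there are $\eps\in(0,1)$ and $r_*,T_*>0$ with the following property. Every doubly odd weak patch solution on $[0,T_*]$ with
\begin{equation}\label{7.1}
(\eps,2)\times(0,2)\subseteq\Omega^0\subseteq Q_3
\end{equation}
satisfies $\{0<x_2<x_1<\frac12r_*\}\subseteq\Omega^{T_*}$ up to a null set.
\end{proposition}

\begin{proof}
All constants here depend only on $\alpha$, and we ignore null sets. Let $G^t\coloneqq Q\setminus\Omega^t$. By \eqref{2.1} we have $|u|\le C_0$. The velocity is tangent to the axes, so
\begin{equation}\label{7.2}
\frac d{dt}\int_{G^t}\psi\,dx=\int_{G^t}(\partial_t\psi+u\cdot\nabla\psi)\,dx
\end{equation}
for every Lipschitz $\psi$ with bounded support in $\overline Q$.

\smallskip
\textbf{The velocity.}
Let $\tilde y\coloneqq(-y_1,y_2)$, $\bar y\coloneqq(y_1,-y_2)$, and
\[
P(x,y)\coloneqq\partial_2K(x-y)-\partial_2K(x-\tilde y).
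\]
The function $\partial_2K$ is even in its first variable and odd in the second, and we have $(x_1+y_1)-|x_1-y_1|\le2x_1$. So for $x,y\in Q$,
\begin{equation}\label{7.3}
P(y,x)=-P(x,y),\qquad|P(x,y)|\ls\min\big\{|x-y|^{-1-2\alpha},\ x_1|x-y|^{-2-2\alpha}\big\},
\end{equation}
and $P(x,\bar y)\le0$. Integrating first in $y_2$, we also find
\[
\int_QP(x,y)\,dy=\int_0^\infty\big[K(x_1-y_1,x_2)-K(x_1+y_1,x_2)\big]\,dy_1=\int_{-x_1}^{x_1}K(s,x_2)\,ds\ge\frac{2x_1}{|x|^{2\alpha}}.
\]
Since $u_1(x)=-\int_{\Omega^t}[P(x,y)-P(x,\bar y)]\,dy$, it follows that on $Q$,
\begin{equation}\label{7.4}
u_1(x)\le-\frac{2x_1}{|x|^{2\alpha}}+\int_{G^t}P(x,y)\,dy,\qquad u_2(x)\ge-\int_{G^t}P^*(x,y)\,dy.
\end{equation}
Here $P^*$ is $P$ with the two coordinates interchanged, and the second inequality follows from the same computation.

\smallskip
\textbf{The moments.}
For $r\in(0,\frac13]$ let
\[
I(t,r)\coloneqq r^{-4}\int_{G^t\cap Q_{3r}}x_1(2r-x_2)_+\,dx.
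\]
This function is continuous, and $r^4I(t,r)$ is nondecreasing in $r$. Any $S\subseteq Q_r$ satisfies $\int_Sx_1\,dx\ge|S|^2/(2r)$, so
\begin{equation}\label{7.5}
\int_{G^t\cap Q_r}x_1\,dx\le r^3I(t,r)\qquad\text{and}\qquad|G^t\cap Q_r|\le\sqrt{2I(t,r)}\,r^2.
\end{equation}

Let $\delta\in(0,1)$ be small, depending only on $\alpha$, and set
\[
\eta\coloneqq\delta^{(1-2\alpha)/4},\qquad r_*\coloneqq\min\{\delta^{1/(4\alpha)},10^{-2}\}.
\]
Let $R$ solve
\[
R'=-\tfrac1{10}R^{1-2\alpha},\qquad R(0)=2\eps\delta^{-1/2}.
\]
It reaches zero at $T_*\coloneqq5R(0)^{2\alpha}/\alpha$. Using in \eqref{7.2} a cutoff that equals $1$ on $Q_1$ and vanishes on $Q\setminus Q_2$, we get $|G^t\cap Q_1|\ls\eps+T_*$ for $t\le T_*$. So, given $\delta$, we can fix $\eps$ such that $R(0)<\frac18r_*$, $C_0T_*\le\frac12r_*$, and $I<\delta$ on $[0,T_*]\times[\frac18r_*,\frac13]$. We claim that
\begin{equation}\label{7.6}
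I(t,r)<\delta\qquad\text{for all }t\in[0,T_*)\text{ and }r\in[R(t),\tfrac13].
\end{equation}
This holds at $t=0$, because $I(0,r)\le\eps^2r^{-2}$ by \eqref{7.1}.

\smallskip
\textbf{Small moments preserve a trapezoid.}
Assume that $I(t,r)\le\delta$ for $t\le t_1$ and $r\in[R(t),\frac13]$, where $t_1<T_*$. For $t\le t_1$ and $r\in[R(t),r_*]$, \eqref{2.1} and \eqref{7.5} give
\begin{equation}\label{7.7}
\sup_x\int_{G^t\cap Q_{16r}}\frac{dy}{|x-y|^{1+2\alpha}}\ls\eta r^{1-2\alpha},\qquad\int_{G^t\setminus Q_r}\frac{dy}{|y|^{2+2\alpha}}\ls\sqrt\delta\,r^{-2\alpha}+1\ls\eta r^{-2\alpha}.
\end{equation}
(For the second bound, sum over dyadic squares.) By \eqref{7.3}, both integrals in \eqref{7.4} are therefore $O(\eta r^{1-2\alpha})$ for $x\in Q_{4r}$. Taking $r=x_1$ and $\delta$ small, we obtain
\[
u_1(x)\le-x_1^{1-2\alpha}\le u_2(x)\qquad\text{when }R(t)\le x_1\le r_*\text{ and }0<x_2\le x_1.
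\]
Hence the function
\[
\psi(t,x)\coloneqq\big(\min\{x_1-R(t),\ x_1-x_2,\ r_*-C_0t-x_1\}\big)_+
\]
satisfies $\partial_t\psi+u\cdot\nabla\psi\le0$ on $[0,t_1]\times Q$. It vanishes on $G^0$ at $t=0$, so \eqref{7.2} yields
\begin{equation}\label{7.8}
\{R(t)<x_1<\tfrac12r_*,\ 0<x_2<x_1\}\subseteq\Omega^t\qquad\text{for }t\le t_1.
\end{equation}

\smallskip
\textbf{The trapezoid keeps the moments small.}
Suppose that \eqref{7.6} first fails at $t_1\in(0,T_*)$, with $I(t_1,r)=\delta$ for some $r\in[R(t_1),\frac18r_*)$. Let $S\coloneqq G^t\cap Q_{4r}$ and $\phi(x)\coloneqq(2r-x_2)_+$. For $t\le t_1$ near $t_1$, \eqref{7.8} shows that $S\cap\{x_2<2r\}\subseteq Q_{2r}$. So the cutoff at $x_1=3r$ in $I(t,r)$ can be smoothed without any effect, and \eqref{7.2} gives
\begin{equation}\label{7.9}
r^4\partial_tI(t,r)=\int_Su_1\phi\,dx-\int_{S\cap\{x_2<2r\}}x_1u_2\,dx.
\end{equation}
The right-hand side is continuous in $t$, and we estimate it at $t=t_1$ using \eqref{7.4}.

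On $Q_{2r}$ we have $|x|^{2\alpha}\le3r^{2\alpha}$, so the term $-2x_1|x|^{-2\alpha}$ contributes at most $-\frac23r^{4-2\alpha}\delta$. By \eqref{7.3} and \eqref{7.7}, the last term in \eqref{7.9} and the integral $\int_S\int_{G^t\setminus S}\phi(x)P(x,y)\,dy\,dx$ are both at most $C\eta r^{1-2\alpha}\int_Sx_1\,dx$. For the self-interaction of $S$ we use antisymmetry:
\begin{align*}
\int_S\int_S\phi(x)P(x,y)\,dy\,dx&=\frac12\int_S\int_S[\phi(x)-\phi(y)]P(x,y)\,dy\,dx\\
&\ls\int_S\int_S\frac{x_1}{|x-y|^{1+2\alpha}}\,dy\,dx\ls\eta r^{1-2\alpha}\int_Sx_1\,dx.
\end{align*}
By \eqref{7.5}, $\int_Sx_1\,dx\le64r^3\delta$. So for small $\delta$, the left derivative satisfies
\[
\partial_tI(t_1,r)\le\big(-\tfrac23+C\eta\big)\delta r^{-2\alpha}\le-\tfrac12\delta r^{-2\alpha}.
\]
For $t\le t_1$ let $r(t)\coloneqq\max\{r,R(t)\}$. Then $I(t,r(t))\ge(r/r(t))^4I(t,r)$. At $t_1$ the right-hand side equals $\delta$ and has left derivative at most $(\frac4{10}-\frac12)\delta r^{-2\alpha}<0$. So $I(t,r(t))>\delta$ for $t$ slightly smaller than $t_1$, contradicting the choice of $t_1$.

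This proves \eqref{7.6}, and hence \eqref{7.8} for all $t<T_*$. The result follows by letting $t\to T_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1.4}]
Choose a smooth simply connected domain $\Omega^0\subseteq(\frac\eps2,3)\times(0,3)$ satisfying \eqref{7.1}, whose boundary meets the horizontal axis in a segment and leaves it at both ends like the graph of $e^{-1/|s|}$. The corresponding doubly odd configuration $z^0$ is admissible and flat of all orders. By uniqueness the solution keeps its symmetries. The four patches remain disjoint, so $\Omega^t$ cannot meet an axis and stays in $Q$. A $C^1$ domain contained in $Q$ cannot have the origin in its closure, so Proposition \ref{P7.1} gives $T\coloneqq T_{z^0}\le T_*$.

If $\alpha<\frac14$, we are done by \eqref{1.5}. So let $\alpha\ge\frac14$ and suppose that \eqref{1.7} fails. Then the lengths are bounded and the curves have tubular neighborhoods of a fixed width. In particular, they stay a fixed distance from the origin. The only incompatible pairs lie in opposite quadrants, so $L(z^t)$ is bounded. We will show that $A_m(z^t)$ is bounded too, which contradicts \eqref{1.6}.

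The distance from a boundary point to the curve reflected across an axis is between one and two times its distance to that axis. Consider a point on an axis that is very close to the boundaries at some time $t\in[t_0,T)$, where $t_0$ is fixed and close to $T$. Since $u$ is bounded, it is close to them on all of $[t_0,T)$. After a rigid motion taking this point to $0$, Lemma \ref{LA.1} and the bound on $L$ show that Lemma \ref{L2.3} applies on $[t_0,T)$. Here $g=-f\le0$, $\gamma\in(2\alpha,1)$, $\nu=1$, and the constants are uniform. It therefore suffices to prove
\begin{equation}\label{7.10}
h(t,s)\ls D\coloneqq h(t,0)+|s|^m
\end{equation}
when $D>0$ is small. We may assume $s>0$, the other case being analogous.

Along every characteristic, $h$ changes by at most a bounded factor. Let $Y_0$ be a backward characteristic from $(t,0)$, and let $Y_1$ be a forward characteristic from $(t_0,Y_0(t_0)+C_1D^{1/m})$. Since $A_m(z^{t_0})<\infty$, we have $h\le C_2D$ on $\{t_0\}\times[Y_0(t_0),Y_1(t_0)]$ and along $Y_0$ and $Y_1$, with $C_2$ depending on $C_1$. Hence
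\[
(Y_1-Y_0)'\ge-C|Y_1-Y_0|-C(C_2D)^{1-2\alpha}.
\]
Take $C_1\coloneqq2e^{CT}$. Since $1-2\alpha>\frac1m$, for small $D$ we get $Y_1-Y_0\ge D^{1/m}\ge s$ on $[t_0,t]$. So a backward characteristic from $(t,s)$ either meets $Y_0$ or $Y_1$, or it ends between them at time $t_0$. In each case $h\le C_2D$ at one of its points, and \eqref{7.10} follows.
\end{proof}

\section{The proof of Theorem \ref{T1.5}}\label{S8}

We take a patch of strength $1$ in the upper half-plane and its reflection with strength $-1$. Near the origin the boundary of the first patch is the graph of $\frac12h_0$, with $h_0$ even and $h_0(0)=0$. Elsewhere it is smooth and disjoint from the axis.

Suppose that an $H^\sigma$ patch solution exists. By compactness its curves are continuous in time in $C^{1,\gamma}$ for each $\gamma<\min\{1,\sigma-\frac32\}$. So for such $\gamma\ne2\alpha$, Lemma \ref{L2.3} applies near the origin for a short time, with $h(0,\cdot)=h_0$. Let $Y_r$ be a characteristic starting from $r$.

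\smallskip
\textbf{Collision of characteristics.}
We first show that it is impossible to have
\begin{equation}\label{8.1}
\lim_{r\to0^+}r\,h_0(r)^{\min\{2\alpha,\gamma\}-1}=0.
\end{equation}
Let $D\coloneqq h_0(r)\le r$ and $t_r\coloneqq rD^{2\alpha-1}$. Then \eqref{8.1} says that $t_rD^{\nu-1}\to0$, so $t_r\to0$ and $r^\nu=o(D^{1-2\alpha})$. For any fixed $C_1$ and $t\le C_1t_r$, it follows that $h$ changes by $o(D)$ along both $Y_0$ and $Y_r$. As long as $0<Y_r-Y_0\le r$, we thus have
\[
(Y_r-Y_0)'\le Cr^\nu-(c-o(1))D^{1-2\alpha}\le-\tfrac c2D^{1-2\alpha},
\]
with $c>0$ the lower bound on $\eta$ from Lemma \ref{L2.3}. So $Y_r$ meets $Y_0$ by the time $2t_r/c$. At that point $h$ equals both $D+o(D)$ and $o(D)$, a contradiction.

Each of the following choices gives $H^\sigma$ data for which \eqref{8.1} holds.
\begin{itemize}
\item If $\sigma<\min\{\frac52,\frac12+\frac1{1-2\alpha}\}$, take $h_0(x)=|x|^\beta$ with $\sigma-\frac12<\beta<\min\{2,\frac1{1-2\alpha}\}$, and $\gamma\in(1-\frac1\beta,\frac12)\setminus\{2\alpha\}$.
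\item If $\alpha>\frac14$ and $\sigma>2$, take the tangent unit discs, for which $h_0(x)\sim x^2$, and $\frac12<\gamma<\min\{2\alpha,\sigma-\frac32\}$.
\item If $\alpha=\frac14$ and $\sigma=\frac52$, take $h_0(x)=x^2|\log|x||^{1/4}$ and $\gamma=\frac34$. (Near $0$, the function $|\log|x||^\beta$ is in $H^{1/2}$ for $\beta<\frac12$, being the trace of a radial $H^1$ function on $\bbR^2$.)
\end{itemize}

\smallskip
\textbf{The case $\alpha=\frac14$ and $\sigma>\frac52$.}
This is the only case left, and here $h(t,\cdot)$ is $C^2$. Let $\gamma\coloneqq\frac34$, so that $\nu=1$. For large $B$ take
\[
h_0(x)\coloneqq x^2+(B-1)x^2\zeta(B^4x),
\]
where $\zeta\ge0$ is an even smooth bump function equal to $1$ near $0$. These data are bounded in $C^{1,3/4}$ uniformly in $B$. So on a short time interval, whose length may depend on $B$, the constants in Lemma \ref{L2.3} are independent of $B$.

Fix a small $t>0$, and then let $r>0$ be small. Along $Y_0$ we have $h=0$, and along $Y_{\pm r}$ we have $h=Br^2e^{O(t)}$. So $d_\pm\coloneqq\pm(Y_{\pm r}-Y_0)$ stay positive, and
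\[
d_+'\le Cd_+-c\sqrt B\,r,\qquad-Cd_-\le d_-'\le Cd_-+C\sqrt B\,r.
\]
After decreasing $c$, we get at time $t$
\[
d_+\le e^{Ct}(1-c\sqrt B\,t)\,r\qquad\text{and}\qquad e^{-Ct}r\le d_-\le C(B)\,r.
\]
As $r$ is arbitrary, $h(t,\cdot)$ has zero first derivative and positive second derivative at $Y_0(t)$. Taylor's formula then shows that as $r\to0$,
\[
\frac{d_+^2}{d_-^2}=(1+o(1))\frac{h(t,Y_r)}{h(t,Y_{-r})}\ge(1+o(1))\,e^{-2Ct}.
\]
Hence $1-c\sqrt B\,t\ge e^{-3Ct}$ for all small $t>0$. This is false when $c\sqrt B>3C$, and the proof of Theorem \ref{T1.5} is finished. \qed

\appendix
\section{Results on the geometry of touching curves}\label{SA}

All configurations in this appendix are admissible and $C^2$. The first lemma is essentially contained in \cite[Appendix A]{JeoZla}.

\begin{lemma}\label{LA.1}
\begin{enumerate}
\item[(a)] If the lengths and curvatures are at most $M$, then $\mu(z^{-1}(B_r(x)))\ls r$ for all $x$ and $r$, and $|\sin\varphi|\ls|w|^{1/2}$.
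\item[(b)] If $L(z)\le M$, then $|\partial w|=|\bT(p)-\bT(q)|\ls|w|^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Split $\Gamma$ into boundedly many arcs of length at most $1/M$. On each of them $\bT(p)\cdot\bT(q)\ge\frac12$, so each is a Lipschitz graph. This gives the first claim. By \cite[Lemma A.3]{JeoZla} with $\beta=1$, closed curves with curvatures at most $M$ and no transversal crossings satisfy $|\sin\varphi|\le12(M|w|)^{1/2}$. Admissible curves do not cross, so (a) follows.

In (b) we may assume that $|w|$ is small. If $p,q$ lie on the same curve, then $|p-q|\le M|w|$ and we are done. Otherwise the two curves are compatible, and (a) gives $\bT(p)=\pm\bT(q)+O(|w|^{1/2})$. At each point of each curve there are inner and outer tangent discs of a fixed radius. The vector $\bN$ points inward if the strength is positive and outward if it is negative. Suppose that the minus sign holds. If the strengths have opposite signs, the two inner discs overlap, contradicting disjointness. If they have the same sign, the inner disc of each patch meets the outer disc of the other, contradicting inclusion.
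\end{proof}

\begin{lemma}\label{LA.2}
If $L(z)\le M$, there is $c\gtrsim1$ with the following property. Let $d(z(p_0),\Gamma^\lambda)\le c$ and $J\coloneqq\{p_0+s:|s|\le c\}$. Then for $p\in J$ there is a unique point $\pi(p)$ on $\Gamma^\lambda$ nearest to $z(p)$, the function $h(p)\coloneqq d(z(p),\Gamma^\lambda)$ is $C^2$ on $J$, and for a fixed $\iota\in\{-1,1\}$,
\begin{equation}\label{A.1}
\begin{gathered}
\pi'=\frac{\bT\cdot(\bT\circ\pi)}{1-\iota h\,(\kappa\circ\pi)},\qquad\iota h'=\bT\cdot(\bN\circ\pi),\\
\iota h''=\big(\kappa-(\kappa\circ\pi)\,\pi'\big)\,\bT\cdot(\bT\circ\pi).
\end{gathered}
\end{equation}
Moreover, $\bT\cdot(\bT\circ\pi)$ and $\pi'$ are both $1+O(h)$ and lie in $[\frac12,2]$.
\end{lemma}

\begin{proof}
For small $c$, the set $z(J)$ lies in a tubular neighborhood of $\Gamma^\lambda$. By admissibility it lies in the closure of one side of $\Gamma^\lambda$. So $z=z\circ\pi+\iota h\,\bN\circ\pi$ on $J$, and differentiation gives \eqref{A.1}. Finally, $1-\bT\cdot(\bT\circ\pi)=\frac12|\bT-\bT\circ\pi|^2\ls h$ by Lemma \ref{LA.1}(b).
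\end{proof}

We recall the following consequence of Taylor's formula. If $g\in W^{n,1}_{\rm loc}(\bbR)$ and $\ell>0$, then
\begin{equation}\label{A.2}
|g^{(i)}(0)|\le C_n\Big(\ell^{-i}\sup_{|s|\le\ell}|g(s)|+\ell^{n-i}\,\mathcal Mg^{(n)}(0)\Big)\qquad(0\le i\le n),
\end{equation}
where for $i=n$ we assume that $0$ is a Lebesgue point of $g^{(n)}$.

\begin{lemma}\label{LA.3}
If $k\ge m$ and $L(z)+A_k(z)+\norm z_{C^m}\le M$, then for all $p,q\in\Gamma$ and $s\in\bbR$,
\[
|z(p+s)-z(q+s)|\ls|z(p)-z(q)|+|s|^k\qquad\text{and}\qquad|\bT(p)-\bT(q)|\ls|z(p)-z(q)|^b.
\]
\end{lemma}

\begin{proof}
We may assume that $d\coloneqq|z(p)-z(q)|$ and $|s|$ are small. Apply Lemma \ref{LA.2} with $p_0=p$ and the curve containing $q$. Flatness gives $h\ls d+|s|^k$ between $p$ and $p+s$. Since $|\pi(p)-q|\le2Md$ and $\pi'=1+O(h)$, we also have $|\pi(p+s)-(q+s)|\ls d+|s|^k$. This proves the first bound. The second follows from it and \eqref{A.2} with $n=m$ and $\ell=d^{1/m}$.
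\end{proof}

The last lemma needs no flatness. It says that the curvatures of two curves at distance at most $y$ can differ substantially only on a set of length about $\sqrt y$.

\begin{lemma}\label{LA.4}
Let $L(z)\le M$, $\beta\in(\frac12,1]$, and $X\coloneqq1+\norm\kappa_{H^\beta}$. For $0<y\ls1$ let
\[
\omega_y(p)\coloneqq\sqrt y+\sup\big\{y^{-1}|\bT(p)-\bT(q)|^2+|\kappa(p)-\kappa(q)|\,:\,|z(p)-z(q)|\le y\big\}.
\]
Then $\omega_y\ls1$ and $\int_\Gamma\omega_y^3\,d\mu\ls\sqrt y\,X^2$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{LA.1}(b), so we may assume that $y$ is small. Let $V(f)$ be the supremum of $\sum_i(\osc_{J_i}f)^2$ over all families of non-overlapping arcs $J_i$. Morrey's inequality on each arc gives $V(\kappa)\ls X^2$. Hence $\varpi(p)\coloneqq\osc_{|s|\le2My}\kappa(p+s)$ satisfies $\varpi\ls1$ and $\int\varpi^2\,d\mu\ls yX^2$.

Fix $\lambda$ and cover $\{p:d(z(p),\Gamma^\lambda)\le y\}$ by boundedly many arcs $J$ as in Lemma \ref{LA.2}. Let $p\in J$, and let $q$ lie on $\Gamma^\lambda$ with $|z(p)-z(q)|\le y$. Then $h(p)\le y$ and $|q-\pi(p)|\le2My$, so \eqref{A.1} gives
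\[
y^{-1}|\bT(p)-\bT(q)|^2+|\kappa(p)-\kappa(q)|\ls y+\varpi(\pi(p))+g(p),\qquad g\coloneqq|h''|+y^{-1}h'^2.
\]
It therefore suffices to show that $\int_{J\cap\{h\le y\}}g^3\,ds\ls\sqrt y\,X^2$. Note that $g\ls1$ on this set, and that $V(h'')\ls X^2$ on $J$ by \eqref{A.1} and monotonicity of $\pi$.

Let $0<\tau\ls1$ and $r\coloneqq\sqrt{y/\tau}$. Split $J$ into $\ls X^2\tau^{-2}$ intervals on each of which $\osc h''\le\tau$. If $|h''|\ge\tau$ throughout such an interval, then $\{0\le h\le y\}$ meets it in a set of length $\ls r$. Otherwise $|h''|\le2\tau$ throughout. Then at any point with $h\le y$ whose distance from the endpoints is at least $r$, Taylor's formula and $h\ge0$ give $0\le y-r|h'|+\tau r^2$. So $h'^2\le4\tau y$ and $g\le6\tau$ there. Altogether,
\[
\big|\{p\in J:h(p)\le y\text{ and }g(p)>6\tau\}\big|\ls X^2\tau^{-2}r=X^2\sqrt y\,\tau^{-5/2}.
\]
Multiplying by $\tau^2$ and integrating over $0<\tau\ls1$ finishes the proof.
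\end{proof}

\end{document}
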